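# Complete localisation, Gumbel fluctuations and a four cities theorem for the parabolic Anderson model in hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the parabolic Anderson model in hyperbolic space with a smooth stationary Gaussian potential of finite range. With probability tending to one, the mass concentrates on a single island of width $t^{-1/6}$. The logarithm of the total mass has Gumbel fluctuations of order $t^{1/3}$. Its space-time scaling limit is a random field whose cells, at a fixed time, form the ideal Poisson–Voronoi tessellation. Almost surely, four islands carry the mass at all large times, and three do not.

## 1. Introduction

Let $\mathbb H$ be hyperbolic space of dimension $d\ge2$ and curvature $-1$, with base point $o$, and put $n=d-1$. Let $\xi$ be a centred Gaussian field with
$$\mathbf E[\xi(x)\xi(y)]=\sigma^2q(d(x,y)),\qquad q(0)=1,\quad\sigma>0 .$$
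**We assume that the covariance is $C^\infty$ on $\mathbb H\times\mathbb H$ and that $q(r)=0$ for $r\ge r_0$.** White noise convolved with a smooth compactly supported kernel is an example.

Let $W$ be the Brownian motion generated by $\Delta$, and set
$$v_{t,x}(dy)=\mathbb E_x\big[e^{\int_0^t\xi(W)};\,W_t\in dy\big],\qquad u(t,x)=v_{t,x}(\mathbb H),\qquad P_{t,x}=v_{t,x}/u(t,x).$$
Then $u$ solves $\partial_tu=\Delta u+\xi u$ with $u(0,\cdot)=1$, and $v_{t,x}$ solves the same equation started from $\delta_x$.

### Previous results

Geng and Xu [GX] found the moment asymptotics of $u$ to second order. The best known quenched result is due to Geng, Wang and Xu [GWX]: almost surely,
$$\log u(t,o)\sim\tfrac35\,t\,k_t^2,\qquad\text{where } k_t:=(4n\sigma^2t/5)^{1/3}.$$
They ask whether the model is completely localised, and what its quenched fluctuations are.

In $\mathbb R^d$, two-term almost sure asymptotics were proved in [GKM]. For i.i.d. potentials on $\mathbb Z^d$, localisation on one island is known for Pareto [KLMS], Weibull [ST, FM] and doubly exponential [BKS] tails. For Pareto tails, the "two cities theorem" of [KLMS] says that two sites suffice almost surely. The same holds on critical Galton–Watson trees [AP]. On supercritical trees, [HKS] gives the growth of the total mass.

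### New results

We answer both questions of [GWX] for smooth covariances; their own theorem needs only a $C^2$ covariance. Put $\chi=d\sqrt{-q''(0)/2}$.

**Theorem 1 (total mass).** There are constants $c_1,c_2,c_3$, depending on $d,\sigma,q$, such that, with
$$A(t)=\frac35\,tk_t^2-\frac{n+4\chi}{5}\,tk_t+c_3t+c_2t^{2/3}+\frac{2d}{3n}\,k_t\log t+c_1t^{1/3},$$
we have
$$\lim_{t\to\infty}\mathbf P\Big(\log u(t,o)\le A(t)+\frac{k_t}{n}\lambda\Big)=\exp(-e^{-\lambda}),\qquad\lambda\in\mathbb R .$$
Almost surely, $\log u(t,o)=A(t)+O(t^{1/3}\log t)$.

The proof determines $c_1,c_2,c_3$, but we do not evaluate them.

Let $\Gamma_{t,z}$ be the probability measure with density proportional to $\exp(-\chi k_t\,d(z,\cdot)^2/2d)$. Write $\|\cdot\|$ for the total variation norm.

**Theorem 2 (complete localisation).** There are $\xi$-measurable local maxima $Z_{t,x}$ of $\xi$ such that, for each $x$,
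$$\|P_{t,x}-\Gamma_{t,Z_{t,x}}\|\to0\quad\text{in probability.}$$
For a deterministic $R_t\sim\frac25tk_t$, the variable $(d(o,Z_{t,o})-R_t)/\sqrt{16R_t/(15n)}$ is asymptotically standard normal.

**Theorem 3 (four cities).** Almost surely, there are points $Z^1_t,\dots,Z^4_t$ and probability vectors $(p^1_t,\dots,p^4_t)$ such that
$$\lim_{t\to\infty}\Big\|P_{t,o}-\sum_{i=1}^4p^i_t\,\Gamma_{t,Z_t^i}\Big\|=0 .$$
Four is optimal. Almost surely,
$$\liminf_{t\to\infty}\ \sup_{y_1,y_2,y_3}P_{t,o}\Big(\bigcup_{i=1}^3B(y_i,t)\Big)<1 .$$

The reason for the number four is that the $j$ best islands have comparable masses with probability about $t^{-(j-1)/3}$. This is integrable exactly when $j\ge5$.

For $\omega\in\partial\mathbb H\cong\mathbb S^n$, let $b_\omega(x)=\lim_{z\to\omega}(d(x,z)-d(o,z))$, and let $d\omega$ be the uniform probability measure. Let $(\alpha_i,\zeta_i,\omega_i)$ be a Poisson process on $\mathbb R^2\times\mathbb S^n$ with intensity $n^{3/2}\pi^{-1/2}e^{n\alpha}\,d\alpha\,d\zeta\,d\omega$.

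**Theorem 4 (scaling limit).** Put $t_\tau=t+\tau\sqrt{3t/k_t}$. In law, locally uniformly in $(\tau,x)\in\mathbb R\times\mathbb H$,
$$\frac{\log u(t_\tau,x)-A(t_\tau)}{k_t}\ \Longrightarrow\ -\min_i\big\{\alpha_i+b_{\omega_i}(x)+(\zeta_i-\tau)^2\big\}.$$
For finitely many $(\tau_j,x_j)$, the pattern of coincidences among the points $Z_{t_{\tau_j},x_j}$ converges in law to the pattern of coincidences among the minimising indices.

For fixed $\tau$, the numbers $\alpha_i+(\zeta_i-\tau)^2$ form a Poisson process of intensity $ne^{na}da$. So the partition of starting points according to their island converges, with no rescaling of space, to the ideal Poisson–Voronoi tessellation of [DCELU]. The island changes on the time scale $t^{1/3}$, whereas in [BKS] it persists for times of order $t$.

### Method

The reduction to local eigenvalues and a point process follows the lattice literature [KLMS, FM, BKS]. The new difficulty is the journey to an island. Its logarithmic cost has order $t^{5/3}$, its random part is as large as the final fluctuations, and Theorem 3 requires it up to $O(1)$. We compute it by a WKB expansion along geodesics from the island. Because geodesics diverge exponentially, the derivatives of the WKB terms do not grow with distance.

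**Conventions.** Write $|f|_j=\sum_{i\le j}|\nabla^if|$ pointwise, $q_z=q(d(z,\cdot))$ and $r_1=r_0+2$. We use the Borell–TIS inequality throughout. In particular, for $\lambda\ge C$,
$$\mathbf P\big(\sup_{B(y,1)}\xi>\lambda\big)\le e^{-(\lambda-C)^2/2\sigma^2},\qquad \mathbf P\big(\sup_{B(y,1)}|\xi|_{10}>\lambda\big)\le e^{-c\lambda^2}.$$
We have $q''(0)<0$ and $q(r)<1$ for $r>0$, since otherwise $\xi$ would be perfectly correlated at arbitrarily large distances. Hence $1-q(r)\ge c\min(r^2,1)$.

## 2. Peaks

Fix a small $\delta>0$, then a large $K$, then a large $h_0$. A *peak* is a critical point $z$ of $\xi$ whose height $h=h_z=\xi(z)$ is at least $h_0$ and which satisfies $|\xi/h-q_z|_{10}(z)<\delta$. A peak is

- *admissible* if $|\xi/h-q_z|_{10}<\delta$ throughout $B(z,4r_1)$;
- *regular* if $|\xi-hq_z|_{10}\le K\sqrt h$ throughout $B(z,4r_1)$.

Regular peaks are admissible. An admissible peak is the unique maximum of $\xi$ in $B(z,4r_1)$, so admissible peaks are at least $4r_1$ apart.

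We attach an energy to each peak by the harmonic approximation [Si]. In normal coordinates at $z$, magnified by $h^{1/4}$, Taylor expansion gives
$$h^{-1/2}(\Delta+\xi-h)=H_0+\sum_{j=1}^7h^{-j/4}H_j+\cdots,\qquad H_0=\Delta_{\mathbb R^d}+\tfrac1{2h}\nabla^2\xi(z)(x,x).$$
Each $H_j$ has polynomial coefficients and parity $(-1)^j$, and depends affinely on the jet of $\xi/h$ at $z$.

The reduced resolvent of $H_0$ at its top eigenvalue preserves the space of polynomials times the ground state. So the Rayleigh–Schrödinger recursion can be solved in this space to order seven. The odd eigenvalue corrections vanish by parity. The resulting approximate eigenvalue of $\Delta+\xi$ is
$$E_z=h+\sum_{j=1}^4h^{1-j/2}e_j,\qquad e_1=-\operatorname{tr}\sqrt{-\nabla^2\xi(z)/2h},$$
where the $e_j$ are smooth functions of the $10$-jet of $\xi/h$ at $z$. At the jet of $q_z$ we have $e_1=-\chi$.

Put $\vartheta(r)=\int_0^r\sqrt{1-q}$.

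**Lemma 5.** Let $z$ be an admissible peak of large height $h$. Let $D\supset B(z,5r_1)$ be a bounded convex domain with $\xi\le h/2$ on $D\setminus B(z,r_1)$. Let $\mu>\mu_2$ be the top two Dirichlet eigenvalues of $\Delta+\xi$ in $D$. Let $\phi>0$ be the $L^2$-normalised principal eigenfunction, and put $\pi_z=\phi\,dy/\|\phi\|_1$. The following hold uniformly.

(a) $\mu=E_z+O(h^{-3/2})$, $\ \mu-\mu_2\ge c\sqrt h$, and $\|\phi\|_1\|\phi\|_\infty\le C$.

(b) If $z$ is regular, then $\|\phi\|_1\phi\asymp e^{-\sqrt h\,\vartheta(r_1)}$ on $\partial B(z,r_1)$. Moreover $\|\pi_z-\Gamma_{t,z}\|\to0$ when $h\to\infty$ and $\sqrt h/k_t\to1$.

*Proof.* Write $r=d(z,\cdot)$. On $D$ we have $h-\xi\ge ch\min(r^2,1)$.

(a) Take any sequence of configurations with $h\to\infty$, and pass to a subsequence along which $\nabla^2\xi(z)/h$ converges. After rescaling, normalised eigenfunctions whose eigenvalues stay bounded are bounded in $H^1$. They are tight in $L^2$ by the lower bound on $h-\xi$. So they converge along subsequences to orthonormal eigenfunctions of $H_0$. Consequently at most one rescaled eigenvalue stays above the midpoint of the top spectral gap of $H_0$.

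The Rayleigh–Schrödinger function, cut off smoothly within $B(z,1)$, has rescaled $L^2$ residual $O(h^{-2})$. This follows from Taylor's theorem and the $C^{10}$ bound on $\xi/h$. Hence there is an eigenvalue within $O(h^{-3/2})$ of $E_z$. It must be $\mu$, and the gap bound follows.

By elliptic regularity, the rescaled $\phi$ converges locally uniformly to the Gaussian ground state of $H_0$. The maximum of $\phi$ lies in $\{\xi\ge\mu\}\subset B(z,Ch^{-1/4})$, so $\|\phi\|_\infty\asymp h^{d/8}$. Also $\int(\mu-\xi)\phi=\int\Delta\phi\le0$. For large fixed $\lambda$ this gives
$$\int_{r>\lambda h^{-1/4}}\phi\le C\lambda^{-2}\int_{r\le Ch^{-1/4}}\phi .$$
So the convergence also holds in $L^1$, and $\|\phi\|_1\asymp h^{-d/8}$. This proves (a) and the last claim of (b).

(b) Regularity gives $\xi-hq=O(\sqrt h\,r^2)$ and $\mu=h-\chi\sqrt h+O(1)$. On $B(z,4r_1)$ we also have $\Delta\vartheta=\chi+O(r^2)$ and $\vartheta'\ge cr$. Put
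$$\varphi_\pm=e^{-\sqrt h\,\vartheta\pm K_1r^2},\qquad \varphi_0=e^{\frac12\sqrt h\,(\vartheta-\vartheta(4r_1))}.$$
Then
$$\frac{(\Delta+\xi-\mu)\varphi_\pm}{\varphi_\pm}=\mp4K_1\sqrt h\,r\vartheta'+O(\sqrt h\,r^2)+O_{K_1}(1),\qquad \frac{(\Delta+\xi-\mu)\varphi_0}{\varphi_0}=-\tfrac34h(1-q)+O(\sqrt h).$$
Choose $K_1$ large, and then $K_2$ large. On the annulus $K_2h^{-1/4}\le r\le4r_1$ we have $\xi<\mu$, the functions $\varphi_+$ and $\varphi_0$ are supersolutions, and $\varphi_-$ is a subsolution.

The function $\|\phi\|_1\phi$ is $\asymp1$ on the inner sphere and bounded on the outer one. The maximum principle gives
$$c\,(\varphi_--\varphi_-(4r_1))\le\|\phi\|_1\phi\le C(\varphi_++\varphi_0).$$
Evaluate at $r_1$, using $\vartheta(4r_1)-\vartheta(r_1)=3r_1$ and $\vartheta(r_1)\le\sqrt2\,r_1$. ∎

**Lemma 6.** For large $E$, the point process $\{(z,E_z)\}$ of peaks has intensity $\nu(E)\,dz\,dE$, where
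$$\nu(E)\sim c\,E^d\exp\big(-E^2I(E^{-1/2})\big).$$
The function $I$ is smooth near $0$, with $I(0)=1/(2\sigma^2)$ and $I'(0)=\chi/\sigma^2$.

Under the Palm law of a peak at $(z,E)$, the peak is regular with probability at least $1-Ce^{-cE}$, and the field outside $B(z,r_1)$ has its unconditioned law.

*Proof.* The weighted Kac–Rice formula [AW, Chapter 6] states that, for $F\ge0$,
$$\mathbf E\sum_{z:\nabla\xi(z)=0}F(z,\xi)=c\int\mathbf E\big[\,|\det\nabla^2\xi(z)|\,F(z,\xi)\ \big|\ \nabla\xi(z)=0\big]\,dz .$$
Being a peak of energy $E$ depends only on the jet at $z$. This jet is independent of the field outside $B(z,r_1)$, which proves the last assertion.

Given $\nabla\xi(z)=0$, the height $h$ is $N(0,\sigma^2)$ and independent of $\xi-hq_z$. Choose linear coordinates on the support of the $10$-jet of $\xi-hq_z$ that make this jet a standard Gaussian vector in $\mathbb R^{N_0}$. Write that vector as $h\mathbf y$.

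The peak condition restricts $\mathbf y$ to a bounded convex neighbourhood of $0$. The intensity of $(h,\mathbf y)$ is
$$h^{d+N_0}\,p(\mathbf y)\exp\big(-\tfrac12h^2(\sigma^{-2}+|\mathbf y|^2)\big)\,dh\,d\mathbf y ,$$
with $p$ smooth and positive.

By the implicit function theorem, $E_z=E$ is equivalent to $h=E\,G(E^{-1/2},\mathbf y)$. Here $G$ is smooth, $G(0,\cdot)=1$ and $\partial_1G(0,0)=\chi$. For small $e$, the function
$$\mathbf y\mapsto\tfrac12G(e,\mathbf y)^2(\sigma^{-2}+|\mathbf y|^2)$$
is uniformly convex, and its minimiser is $O(e)$. Let $I(e)$ be its minimum. Laplace's method with large parameter $E^2$ gives the formula for $\nu$. It also shows that $|h\mathbf y|\le C\sqrt h$ outside an event of Palm probability $Ce^{-cE}$.

Given the jet, $\xi-hq_z$ is a fixed linear function of $h\mathbf y$ plus an independent smooth centred Gaussian field. Borell–TIS now gives the bound on irregularity, provided $K$ is large. ∎

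## 3. Reduction to tubes

From now on $T$ is large, and
$$k=k_T,\qquad R=\frac{k^4}{2n\sigma^2}=\frac25Tk,\qquad\ell=\log^2k .$$
We choose $\varepsilon$ small, and then $\eta\le\varepsilon/10$ small. Constants $c,C$ do not depend on $\varepsilon$ or $\eta$ unless indicated. All estimates are uniform in
$$t\in[T,(1+\eta)T],\qquad x\in B(o,L),$$
where $L$ is arbitrary and fixed. "With overwhelming probability" (w.o.p.) means with probability $1-O(T^{-p})$ for every $p$.

Let $\mathcal I=[(1-3\varepsilon)k^2,(1+3\varepsilon)k^2]$. Let $\rho_z=d(o,z)$, and let $\omega_z$ be the direction of $z$ from $o$. Let $\mathcal Z$ be the set of admissible peaks with $E_z\in\mathcal I$ and $|\rho_z/R-1|\le7\varepsilon$.

Given $z$, let $r=d(z,\cdot)$. Call the ray from $z$ through $o$ the *axis*, and let $\theta$ be the angle at $z$ with the axis. Define
$$w=\log\big(1+(e^{2r}-1)\sin^2(\theta/2)\big).$$
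This is $r$ plus the Busemann function of the axis, normalised to vanish at $z$. Hence $w$ is convex, vanishes on the axis, and satisfies
$$w(y)\le d(o,y)+d(y,z)-\rho_z,\qquad|\nabla w|\le2,\qquad\partial_rw\ge2(1-e^{-w}),\qquad\Delta w=n\coth r+n. \tag{1}$$
The formula for $w$ also gives
$$\operatorname{vol}\{w\le j,\ r\le3R\}\le CRe^{nj/2}. \tag{2}$$
The *tube* of $z$ is the convex set $D_z=\{w<12\varepsilon R,\ r<2R\}$.

**Lemma 7.** There is $c_\varepsilon>0$ such that, w.o.p., the paths not contained in any single tube $D_z$, $z\in\mathcal Z$, contribute at most $\exp((\frac35-c_\varepsilon)Tk^2)$ to $u(t,x)$.

*Proof.* **The field.** Let $p_0$ be a large absolute constant. The following three properties hold w.o.p.

(i) For all $p\ge0$, $\ \sup_{B(o,pR)}\xi\le(1+\eta)k^2\sqrt{p+\eta}$.

This is a union bound over unit balls and integer radii.

(ii) For every $y\in B(o,2p_0R)$, the set $\{\xi>\eta k^2\}\cap B(y,k)$ can be covered by $N=N(\eta)$ balls of radius $r_0+5$.

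Otherwise, in a fixed cover by unit balls of bounded overlap, there are $N$ balls that meet $\{\xi>\eta k^2\}$ and have mutual distances between $r_0$ and $3k$. By independence, this has probability at most $\exp(CR+CNk-N\eta^2nR/2)$.

(iii) Every $y\in B(o,(1+2\varepsilon)R)$ with $\xi(y)\ge(1-\varepsilon)k^2$ is within distance $1$ of an admissible peak of height at least $\xi(y)$.

To see this, note that w.o.p. $|\nabla\xi|\le Ck^2$ on $B(o,2R)$. So the nearest point $y'$ of a fixed $k^{-1}$-net has $\xi(y')\ge(1-2\varepsilon)k^2$. The expected number of such net points is at most $e^{7n\varepsilon R}$. The field $\xi-\xi(y')q_{y'}$ is independent of $\xi(y')$. By Borell–TIS, w.o.p. its $C^{10}$ norm on $B(y',5r_1)$ is at most $C\sqrt\varepsilon k^2$ for all these net points. The maximum of $\xi$ on $B(y',1)$ then lies within $C\varepsilon^{1/4}$ of $y'$, and is an admissible peak.

**The paths.** Let $\tau_0=0$, and let $\tau_{j+1}$ be the first exit time from $B(W_{\tau_j},k)$ after $\tau_j$. Put
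$$J=\max\{j:\tau_j\le t\},\qquad p=kJ/R,\qquad m=k^{-2}\max_{[0,t]}\xi(W)^+ .$$
By (i), $m\le(1+\eta)\sqrt{p+2\eta}$.

The exit time $\tau_*$ from a unit ball, started at its centre, satisfies $\mathbb E e^{-\kappa^2\tau_*}\le e^{-(1-o(1))\kappa}$ as $\kappa\to\infty$. Indeed, $f=\exp(\kappa\sqrt{r^2+1/\kappa})$ satisfies $\Delta f\le(\kappa^2+C\kappa^{3/2})f$, and optional stopping applies.

Consider a step started at $y$. Between first reaching distance $i$ from $y$ and first reaching distance $i+1$, the path exits a unit ball from its centre. By (ii), for all but $C_\eta$ integers $i\le k-1$, the shell $\{i-1\le d(y,\cdot)\le i+1\}$ avoids $\{\xi>\eta k^2\}$. Hence, for fixed $\lambda>0$ and $j\le p_0R/k$, the strong Markov property gives
$$\mathbb E_x\exp\Big(-\lambda k^2\int_0^{\tau_j}1_{\{\xi(W)\le\eta k^2\}}\Big)\le e^{-(1-o(1))\sqrt\lambda\,jk^2}. \tag{3}$$

The same argument without the indicator gives $\mathbb P_x(J\ge j)\le e^{tk^2-jk^2/2}$ for every $j$. So the paths with a given value $p\ge p_0$ contribute at most $\exp(Tk^2(2+4\sqrt p-p/5))$. The sum of these contributions is at most $1$.

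For a given $p\le p_0$ and $\lambda\in\{2\eta,3\eta,\dots\}$, (3) bounds the contribution of the paths with $m\le\lambda$ by
$$\exp\Big(Tk^2\big[(1+\eta)\lambda-\tfrac25p\sqrt{\lambda-\eta}+o(1)\big]\Big).$$
On $\{0\le m\le\sqrt p\}$ we have
$$m-\tfrac25p\sqrt m\le m-\tfrac25m^{5/2}\le\tfrac35,$$
with equality throughout only at $m=p=1$. Take $\lambda$ within $2\eta$ of $m$. By compactness, if $\eta$ is small, the paths with $|p-1|>\varepsilon$ or $|m-1|>\varepsilon$ obey the stated bound.

Any remaining path stays in $B(o,(1+\varepsilon)R+2k)$. By (iii), it comes within distance $1$ of an admissible peak $z$ with $h_z\ge(1-\varepsilon)k^2$. By (i), $\rho_z\ge(1-3\varepsilon)R$ and $h_z\le(1+2\varepsilon)k^2$. So $z\in\mathcal Z$.

A point $y$ visited before this moment satisfies $d(o,y)+d(y,z)\le(1+\varepsilon)R+O(k)$. A point $y$ visited afterwards satisfies $d(y,z)\le5\varepsilon R$. In both cases (1) gives $y\in D_z$. ∎

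## 4. The cost of the journey

Fix $z$ with $|\rho_z/R-1|\le7\varepsilon$, and fix $E\in\mathcal I$. Put
$$s=s(E)=\tfrac n2+\sqrt{E+n^2/4},\qquad\text{so that } s^2-ns=E.$$
In polar coordinates $(r,\varsigma)$ about $z$, let $\mathcal Jf(r,\varsigma)=\int_{r_1}^rf(r',\varsigma)\,dr'$. On $\{r\ge r_1\}$ define
$$S_1=\mathcal J\xi,\qquad S_{j+1}=\mathcal J\Big(\Delta S_j+\sum_{a+b=j}\nabla S_a\cdot\nabla S_b\Big),\qquad S=\sum_{j=1}^4(2s)^{-j}S_j ,$$
where $a,b\ge1$.

Negative curvature enters through the following estimate, valid for $j\ge1$:
$$|\nabla\mathcal Jf|_{j-1}(r,\varsigma)\le C|f|_{j-1}(r,\varsigma)+C\int_{r_1}^re^{-(r-r')}|f|_j(r',\varsigma)\,dr'. \tag{4}$$
To prove it, let $\Omega_a$ be the standard rotation fields about $z$. On $\{r\ge1\}$, the fields $\partial_r$ and $e^{-r}\Omega_a$ have bounded covariant derivatives of every order. The inverse metric is $\partial_r^2+\sinh^{-2}r\sum_a\Omega_a^2$. Therefore
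$$|\nabla f|_{j-1}\asymp\sum_{1\le i+l\le j}e^{-lr}|\partial_r^i\Omega^lf|,$$
where $\Omega^l$ ranges over products of $l$ rotation fields. Now use $\partial_r\mathcal Jf=f$ and $\Omega_a\mathcal J=\mathcal J\Omega_a$.

For a large constant $C_0$, put
$$M=1\vee\sup_{D_z\setminus B(z,r_1)}\big(|\xi|_8^2-C_0w\big),\qquad\mathsf m=\sqrt{M+C_0w}.$$
The function $\mathsf m$ is nondecreasing along rays from $z$. Repeated use of (4) gives, on $D_z\setminus B(z,r_1)$,
$$|\nabla S_1|_7+|\nabla S_2|_5\le C\mathsf m,\qquad|\nabla S_3|_3+|\nabla S_4|_1\le C\mathsf m^2. \tag{5}$$

Let $\tau_B$ be the hitting time of $\overline B(z,r_1)$, and let $\tau_D$ be the exit time from $D_z$.

**Lemma 8.** Suppose that $M\le\sqrt\varepsilon R$ and $\mu=E+O(k^{-3})$. Put
$$f(y)=\mathbb E_y\big[e^{\int_0^{\tau_B}(\xi(W)-\mu)};\ \tau_B<\tau_D\big].$$
Then
$$\log f(x)\le-s\,(d(x,z)-r_1)+S(x)+C(1+M^{3/2}/k).$$
If $M\le k^{2/3}$, then
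$$\log f(x)=-s\,(d(x,z)-r_1)+S(x)+O(1).$$

*Proof.* On $D_z\setminus B(z,r_1)$ we have $|\xi|\le\mathsf m\le C\varepsilon^{1/4}k^2<\mu$. So the maximum principle holds for $\mathcal L=\Delta+\xi-\mu$. The function $f$ solves $\mathcal Lf=0$, with $f=1$ on $\{r=r_1\}$ and $f=0$ on $\partial D_z$.

Put $\psi=e^{-s(r-r_1)+S}$. The recursion defining the $S_j$ gives
$$\frac{\mathcal L\psi}{\psi}=E-\mu-ns(\coth r-1)+(2s)^{-4}\Delta S_4+\sum_{a,b\le4,\ a+b\ge4}(2s)^{-a-b}\,\nabla S_a\cdot\nabla S_b .$$
By (5),
$$|\nabla S|\le C\mathsf m/k,\qquad|\mathcal L\psi/\psi|\le C(k^{-3}+ke^{-r}+k^{-4}\mathsf m^3).$$

We absorb this error with a corrector. For a large constant $K_3$, put
$$\gamma=K_3(k^{-4}+k^{-5}M^{3/2}),\qquad F=\gamma r+k^{-3}w^2-K_3e^{-r},\qquad Q=\gamma+k^{-3}w1_{\{w\ge1\}}+K_3e^{-r}.$$
By (1), $\partial_rF\ge Q$ and $|\nabla F|+|\Delta F|\le C(Q+k^{-3})$. For $\psi_\pm=\psi e^{\pm F}$ we obtain
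$$\Big|\frac{\mathcal L\psi_\pm}{\psi_\pm}\pm2s\,\partial_rF\Big|\le C(k^{-3}+ke^{-r}+k^{-4}\mathsf m^3)+C(1+\mathsf m/k+Q)\,Q .$$
Since $w\le12\varepsilon R$,
$$k^{-4}\mathsf m^3\le Ck^{-4}M^{3/2}+C\sqrt\varepsilon\,k^{-2}w1_{\{w\ge1\}} .$$
Choose $K_3$ large, and then $\varepsilon$ small. Each of the two error terms is then at most $sQ/2$. Hence $\mathcal L\psi_+\le0\le\mathcal L\psi_-$.

On $\{r=r_1\}$ we have $\psi=1$ and $F\ge-K_3$. Put $\kappa=\max_{\partial D_z}e^{-2F}$. The maximum principle gives
$$e^{-K_3}(\psi_--\kappa\psi_+)\le f\le e^{K_3}\psi_+ .$$
At $x$ we have $w\le2L$ and $r\le\frac32R$, so $F(x)\le\frac32\gamma R+o(1)$. This proves the upper bound.

If $M\le k^{2/3}$, then $2\le\gamma R\le C$. On $\partial D_z$, either $r=2R$ or $w=12\varepsilon R$. In both cases $F\ge2\gamma R-o(1)$. Therefore $\kappa e^{2F(x)}\le\frac12$, which proves the lower bound. ∎

Write $S(r)$ for the value of $S$ at distance $r$ along the axis.

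**Lemma 9.** Let $\xi$ have its unconditioned law.

(a) For each $\lambda\ge1$ and $r\in[r_1,2R]$, with probability at least $1-Ce^{-\lambda}$,
$$M\le C(\lambda+\log k),\qquad|S(r)|\le C(k\sqrt\lambda+\lambda).$$

(b) If $T\to\infty$ and $r/s^4\to1/(2n\sigma^2)$, then $S(r)/s$ converges in law to a normal variable. The limit law depends only on $d,\sigma,q$.

*Proof.* By (1) and (2), the set $\{w\le j\}\cap D_z$ is covered by $CRe^{nj/2}$ unit balls. For large $C_0$, a union bound gives $\mathbf P(M>\lambda)\le CRe^{-c\lambda}$.

In a parallel frame along the axis, $\xi$, $\nabla S_1$, $\Delta S_1$ and $\Delta S_2$ are centred Gaussian processes. We claim that their covariances are bounded by $Ce^{-c|r-r'|}$.

To see this, split $\xi$ by a smooth partition of unity in $r$, with the $i$-th piece supported in $|r-i|\le1$. By (4), applied at most twice, the $i$-th piece contributes at most $Ce^{-|r-i|/2}$ in $L^2(\mathbf P)$ to each process at $r$. Pieces with $|i-i'|>r_0+2$ are independent. The claim follows.

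On the axis,
$$S=\frac{\mathcal J\xi}{2s}+\frac{\mathcal J\Delta S_1}{(2s)^2}+\frac{\mathcal J\Delta S_2}{(2s)^3}+\frac{\mathcal J|\nabla S_1|^2}{(2s)^3}+\frac{S_4}{(2s)^4}.$$
The first three numerators are centred Gaussian variables of variance $O(R)$. The last term is $O(M)$ by (5).

The covariance operator of $\nabla S_1$ on $L^2([r_1,r])$ has bounded norm. So $(\mathcal J|\nabla S_1|^2)^{1/2}$ has Gaussian concentration on the scale $O(1)$, around a mean that is $O(\sqrt R)$. These facts prove (a).

For (b), note that $\operatorname{Var}\mathcal J\xi(r)\sim2\sigma^2r\int_0^\infty q$. Also
$$\nabla S_1(r)=\xi(r)\,\partial_r+\int_{r_1}^r\frac{\sinh r'}{\sinh r}\,\nabla^\perp\xi(r')\,dr' ,$$
so $\mathbf E|\nabla S_1(r)|^2$ converges as $r\to\infty$, by stationarity along the axis. After division by $s$, the first term of $S$ therefore converges to a centred normal variable. The fourth converges in probability to a constant, and the other three converge to zero. ∎

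## 5. A Poisson description of the solution

For a constant $c_*$ to be fixed below, define
$$\Theta(E)=\frac{E^2I(E^{-1/2})-d\log E}{n}+c_*,\qquad g(E)=s(E)\Theta(E),\qquad A^*(t)=\max_E\,(tE-g(E)).$$
The maximum is over $E$ above a large fixed constant. Let $E_t$ be the maximiser, and put $\beta^2=15/(16n\sigma^2)$. By Lemma 6,
$$g'(E)\sim\frac{5E^{3/2}}{4n\sigma^2},\qquad g''(E)\sim2\beta^2\sqrt E,\qquad E_t\sim k_t^2 .$$
In particular,
$$\mathcal D_t(E):=A^*(t)-tE+g(E)\asymp k(E-E_t)^2\qquad(E\in\mathcal I). \tag{6}$$

We now expand $A^*$. Write $g=g_0-\frac dn\,s\log E$. Then $g_0(E)/E^{5/2}$ is a smooth function of $E^{-1/2}$ near $0$, and
$$g_0(E)=\frac{E^{5/2}+(2\chi+n/2)E^2+O(E^{3/2})}{2n\sigma^2}.$$
By the implicit function theorem, the Legendre transform of $g_0$ is $t^{5/3}$ times a smooth function of $t^{-1/3}$. Its first two terms are $\frac35tk_t^2-\frac{n+4\chi}5tk_t$.

The term $\frac dn s\log E$ has derivative $O(k^{-1}\log k)$ on $\mathcal I$. So it changes the maximum by its value at the unperturbed maximiser, up to $o(1)$. Thus, for suitable $c_1,c_2,c_3$,
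$$A^*(t)=A(t)+O(\log t). \tag{7}$$

For a peak $z$, put $a_z=\rho_z-\Theta(E_z)$. Consider peaks with $E_z\in\mathcal I$ and $|\rho_z/R-1|\le7\varepsilon$. They satisfy $|a_z|\le C\varepsilon R$. By Lemma 6, the triples $(a_z,E_z,\omega_z)$ have intensity
$$(1+o(1))\,c\,e^{nc_*}e^{na}\,da\,dE\,d\omega, \tag{8}$$
with $o(1)$ uniform. The constraint on $\rho_z$ holds automatically when $E_z\in\mathcal I$ and $|a_z|\le\ell$.

Let $S_z$ and $M_z$ be the objects of Section 4 with $E=E_z$. When $|a_z|\le\ell$, put
$$Y_z=\frac{S_z(\Theta(E_z)-\sqrt k)}{s(E_z)}+r_1-\vartheta(r_1),\qquad\alpha_z=a_z-Y_z .$$
Here $S_z$ is evaluated on the axis, about $\sqrt k$ short of $o$. This makes the marks $Y_z$ independent in separated directions.

Let $\mathcal Z_0$ be the set of regular peaks in $\mathcal Z$ with $|a_z|\le\ell$ and $|\alpha_z|\le\ell/2$.

**Proposition 10.** For a suitable $c_*$, the process $\{(\alpha_z,E_z,\omega_z):z\in\mathcal Z_0\}$ can be coupled to coincide w.o.p. with a Poisson process on $[-\ell/2,\ell/2]\times\mathcal I\times\mathbb S^n$ of intensity
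$$(1+o(1))\,\beta\, n^{3/2}\pi^{-1/2}e^{n\alpha}\,d\alpha\,dE\,d\omega,$$
with $o(1)$ uniform. Moreover, w.o.p. distinct points of $\mathcal Z_0$ are at distance at least $R$.

*Proof.* First drop the admissibility and regularity requirements. By Lemma 6, the Palm law of $Y_z$ depends on $(z,E_z)$ only through $E_z$. By (8), the intensity of $(\alpha,E,\omega)$ then has density
$$(1+o(1))\,c\,e^{nc_*}e^{n\alpha}\,\mathbf E\big[e^{nY};\,|\alpha+Y|\le\ell\big].$$
By Lemma 9(b), $Y$ converges in law, uniformly in $E\in\mathcal I$. By Lemma 9(a), it has Gaussian tails up to level $k$, which is much larger than $\ell$. So the expectation converges uniformly to a positive constant that does not depend on $c_*$. Choose $c_*$ to obtain the stated normalisation. Restoring the two requirements removes total intensity at most $e^{C\ell-ck^2}$.

For the Poisson approximation we use the following form of the Chen–Stein theorem [AGG, Theorem 2]. Suppose that each indicator $X_i$ is independent of the family of indicators outside a neighbourhood $\mathcal N_i\ni i$. Then $(X_i)$ is within total variation distance
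$$4\sum_i\sum_{j\in\mathcal N_i}\mathbf EX_i\,\mathbf EX_j+4\sum_i\sum_{j\in\mathcal N_i\setminus\{i\}}\mathbf E[X_iX_j]$$
of a vector of independent Poisson variables with the same means.

Our points in direction $\omega$ are determined by the field within distance $5r_1$ of the ray in direction $\omega$, outside $B(o,0.9\sqrt k)$. For directions at angle greater than $\theta_0=e^{-\sqrt k/2}$, these regions are more than $r_0$ apart. So our process is independent on sets of directions separated by $\theta_0$.

Distinct regular peaks are more than $r_0$ apart, and jets at such distances are independent. Hence the pair intensity of $\mathcal Z_0$ is at most the product of the intensities (8).

Apply the theorem to the occupation indicators of a fine partition of the state space. Both sums are at most $\theta_0^ne^{C\ell}$, uniformly in the partition. Both point processes are finite and simple, so refining the partition gives the coupling.

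The same pair bound shows that w.o.p. all angles between points of $\mathcal Z_0$ exceed $\theta_0$. This gives the last claim. ∎

For $z\in\mathcal Z_0$ define
$$\Psi_z(t,x)=tE_z-g(E_z)-s(E_z)\big(\alpha_z+b_{\omega_z}(x)\big).$$
By Proposition 10, w.o.p. every unit subinterval of $\mathcal I$ contains the energy of a point with $\alpha_z\le\frac2n\log\log k$. By (6),
$$\max_{z\in\mathcal Z_0}\Psi_z(t,x)\ge A^*(t)-Ck\log\log k\quad\text{w.o.p.} \tag{9}$$

Let $\pi_z$ be the measure of Lemma 5 for the domain $D_z$.

**Proposition 11.** W.o.p., $\#\mathcal Z_0\le e^{C\ell}$ and, uniformly in $t$ and $x$,
$$\Big\|v_{t,x}-\sum_{z\in\mathcal Z_0}U_z(t,x)\,\pi_z\Big\|=o(u(t,x)),$$
where the weights satisfy $|\log U_z(t,x)-\Psi_z(t,x)|\le C$.

*Proof.* **Step 1: first moment bounds.** Apply Lemma 9(a) under the Palm law with $\lambda=(n+1)(a_z^++\ell)$, and integrate against (8). W.o.p., every $z\in\mathcal Z$ satisfies
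$$M_z\le C(a_z^++\ell),\qquad|S_z(\rho_z)|\le C\Big(k\sqrt{a_z^++\ell}+a_z^++\ell\Big). \tag{10}$$
In particular $M_z\le\sqrt\varepsilon R$, so Lemmas 5 and 8 apply in $D_z$.

By (8) and Markov's inequality, w.o.p.
$$\sum_{z\in\mathcal Z}e^{-(n+1)a_z^+}\le e^\ell. \tag{11}$$
This gives $\#\mathcal Z_0\le e^{C\ell}$ and $\#\mathcal Z\le e^{CR}$.

Likewise, w.o.p. no $z\in\mathcal Z$ has $a_z<-\ell/3$, and every $z\in\mathcal Z$ with $|a_z|\le\ell$ is regular and has $|Y_z|\le C\sqrt\ell$. So every $z\in\mathcal Z\setminus\mathcal Z_0$ has $a_z>\ell/3$.

**Step 2: one tube.** Fix $z\in\mathcal Z$. Let $v^z_{t,x}$ be the part of $v_{t,x}$ coming from paths that stay in $D_z$. With $\mu,\phi,f$ as in Lemmas 5 and 8, put
$$U_z=e^{t\mu}\phi(x)\|\phi\|_1 .$$
For a function $\varphi$ with $|\varphi|\le1$, let
$$X(t',y)=\int\varphi\,dv^z_{t',y}-e^{t'\mu}\phi(y)\int\varphi\phi .$$
The time-one semigroup has norm at most $Ce^h$ from $L^2$ to $L^\infty$. So, for $t'\ge t/2$,
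$$|X(t',y)|\le Ce^he^{(t'-1)\mu_2}\operatorname{vol}(D_z)^{1/2}\le e^{t'\mu-cR}.$$
The last inequality uses $t'(\mu-\mu_2)\ge cR$ and $\operatorname{vol}(D_z)\le e^{C\varepsilon R}$.

The function $X$ solves the Dirichlet problem for $\partial_{t'}-\Delta-\xi$. Apply the Feynman–Kac formula stopped at $\tau_B\wedge\tau_D\wedge(t/2)$. Before this time, $\xi(W)\le C\varepsilon^{1/4}k^2$. Taking the supremum over $\varphi$ gives
$$\|v^z_{t,x}-U_z\pi_z\|\le e^{t\mu-cR}f(x)+e^{0.55\,Tk^2}. \tag{12}$$

Also,
$$\phi(x)=\mathbb E_x\big[e^{\int_0^{\tau_B}(\xi(W)-\mu)}\phi(W_{\tau_B});\ \tau_B<\tau_D\big].$$
So Lemma 5 gives $U_z\le Ce^{t\mu}f(x)$ for every $z\in\mathcal Z$. For regular $z$ it gives
$$U_z\asymp e^{t\mu-\sqrt h\,\vartheta(r_1)}f(x).$$
In the regular case, the first error term in (12) is therefore $o(U_z)$.

**Step 3: the weights.** We have
$$t\mu=tE_z+O(1),\qquad\sqrt h=s(E_z)+O(1),\qquad d(x,z)=\rho_z+b_{\omega_z}(x)+O(e^{-R}).$$
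For $z\in\mathcal Z_0$, (5) and (10) give $S_z(x)=S_z(\Theta(E_z)-\sqrt k)+o(1)$. Lemma 8 then yields $\log U_z=\Psi_z+O(1)$.

For $z\in\mathcal Z\setminus\mathcal Z_0$, we have $\ell/3<a_z\le C\varepsilon R$. Lemma 8, (5) and (10) give
$$t\mu+\log f(x)\le A^*(t)-s(E_z)a_z+C\big(k\sqrt{a_z}+a_z+a_z^{3/2}/k\big)\le A^*(t)-ka_z/2 .$$
By (11) and (12), these tubes contribute in total at most
$$e^{A^*(t)-k\ell/7}+e^{0.56\,Tk^2}.$$
By (9), this is $o(\sum_{\mathcal Z_0}U_z)$. The same is true of the bound in Lemma 7, because $A^*(t)\ge(\frac35-o(1))Tk^2$.

**Step 4: summation.** The unit balls around the points of $\mathcal Z_0$ are disjoint. As measures,
$$\sum_{z\in\mathcal Z_0}1_{B(z,1)}\,v^z_{t,x}\ \le\ v_{t,x}\ \le\ \sum_{z\in\mathcal Z}v^z_{t,x}+v',$$
where $v'$ is the contribution bounded in Lemma 7. Since $\pi_z(B(z,1))\to1$ uniformly, both outer measures are within $o(\sum_{\mathcal Z_0}U_z)$ of $\sum_{\mathcal Z_0}U_z\pi_z$. ∎

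## 6. Proofs of the theorems

Proposition 11 implies that, w.o.p.,
$$\log u(t,x)=\max_{z\in\mathcal Z_0}\Psi_z(t,x)+O(\ell). \tag{13}$$
It also implies that the peaks whose value $\Psi_z$ lies more than $\log^3k$ below the maximum carry, together, a fraction $o(1)$ of the mass.

For the almost sure statements we apply the Borel–Cantelli lemma along $T=(1+\eta)^j$.

### Theorems 1, 2 and 4

Given $t$, take $T=t/(1+\eta/2)$, and put $\zeta_z=\beta(E_z-E_t)$. By Proposition 10, the process $\{(\alpha_z,\zeta_z,\omega_z)\}$ converges to the Poisson process of Theorem 4, in total variation on compact sets.

Since $\sqrt{3t/k_t}=2\beta k_t$ and $g''(E_t)\sim2\beta^2k_t$, we have $\beta(E_{t_\tau}-E_t)\to\tau$. Therefore, locally uniformly in all variables,
$$\frac{A^*(t_\tau)-\Psi_z(t_\tau,x)}{k_t}=\alpha_z+b_{\omega_z}(x)+(\zeta_z-\tau)^2+o(1).$$

Let $(\tau,x)$ range over a compact set. By (6), the left side is at least
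$$\min(2\alpha_z,\alpha_z/2)+c\,\zeta_z^2-C$$
for every $z\in\mathcal Z_0$. The sublevel sets of this function have finite measure for $e^{n\alpha}d\alpha\,d\zeta$. So, with probability arbitrarily close to one, only points in a fixed compact set come within $1$ of the minimum. With (7) and (13), this proves the convergence of the field in Theorem 4.

Define $Z_{t,x}$ to be the regular peak $z$ that maximises $P_{t,x}(B(z,1))$, with ties broken measurably. At a fixed $(\tau,x)$, the limiting minimiser is almost surely unique and is separated from the other points by a positive gap. The gap between the two largest values of $\Psi_z$ is therefore of order $k$ in probability. Proposition 11 and Lemma 5(b) now give complete localisation. They also identify $Z_{t_\tau,x}$ with the minimising point, with probability tending to one. This completes the proof of Theorem 4.

The points $(\alpha_i+\zeta_i^2,\zeta_i)$ form a Poisson process of intensity $ne^{na}da\otimes N(0,\frac1{2n})$. Hence $-n\min_i(\alpha_i+\zeta_i^2)$ is standard Gumbel, which is the limit law in Theorem 1.

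The minimising $\zeta_i$ has law $N(0,\frac1{2n})$. Put $R_t=\Theta(E_t)$. For the winning peak,
$$\rho_z=\Theta(E_z)+O(\ell)=R_t+(1+o(1))\frac{k_t^2}{n\sigma^2\beta}\,\zeta_z+O(\ell).$$
Since $\frac1{2n}\big(k_t^2/(n\sigma^2\beta)\big)^2\sim16R_t/(15n)$, this completes the proof of Theorem 2.

Finally, the probability that some $\alpha_z$ is less than $-3\log k$ is $O(1/k)$. Together with (7), (9), (13) and Borel–Cantelli, this gives the almost sure bound in Theorem 1. ∎

### Theorem 3: four islands suffice

Put
$$V_z(t)=\frac{A^*(t)-\Psi_z(t,o)}{k}=\frac{\mathcal D_t(E_z)+s(E_z)\alpha_z}{k}.$$
We work with the Poisson process of Proposition 10. By (6), for fixed $t$ the values $V_z(t)$ form a Poisson process whose density at $a$ is at most
$$C\max(e^{2na},e^{na/2}). \tag{14}$$

Call $z$ a *contender* at time $t$ if $\Psi_z(t,o)$ is within $\log^3k$ of the maximum. By (9), a contender has $V_z(t)\le C\log\log k$. Since $\alpha_z\ge-\ell/2$, (6) gives $|E_z-E_t|\le C\log k$. Also $V_z'(t)=(E_t-E_z)/k$.

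Suppose there are five contenders at some time in $[T,(1+\eta)T]$. Then at a neighbouring integer time, five of the values $V_z$ lie below $C\log\log k$ and within $2k^{-1}\log^3k$ of one another. By (14), at a given integer time this has probability at most $(\log k)^Ck^{-4}$.

There are $O(k^3)$ integer times in the interval. So the total probability is at most $(\log k)^C/k$, which is summable along $T=(1+\eta)^j$.

Thus, almost surely, there are at most four contenders at all large times. They carry a fraction $1-o(1)$ of the mass. Each has $\sqrt{h_z}/k_t\to1$, so Lemma 5(b) lets us replace $\pi_z$ by $\Gamma_{t,z}$.

### Theorem 3: three islands do not suffice

Fix large constants $N$ and $\Lambda$. The interval $\{E_t:T\le t\le(1+\eta)T\}$ contains at least $c_\eta k^2$ disjoint unit intervals $\mathcal I_j$. Each time window $\mathcal T_j=\{t:E_t\in\mathcal I_j\}$ has length $\asymp k$.

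For a large fixed $K_4$, consider the boxes
$$\mathcal B_j=\{E\in\mathcal I_j,\ |\alpha+N|\le K_4\}.$$
Let $\mathcal F_j$ be the event that $\mathcal B_j$ contains exactly four Poisson points, and that at some $t\in\mathcal T_j$ their four values $\Psi(t,o)$ lie within $2\Lambda$ of one another. These events are independent. We claim that, for large $T$,
$$\mathbf P(\mathcal F_j)\ge c_N\Lambda^2k^{-2}. \tag{15}$$

To prove this, take $E_1$ in the first third of $\mathcal I_j$, $E_2$ in the last third, and $|\alpha_1+N|\le1$. The equation $\Psi_i(t,o)=\Psi_1(t,o)$ reads
$$\alpha_i=\frac{s(E_1)\alpha_1+\mathcal D_t(E_1)-\mathcal D_t(E_i)}{s(E_i)} .$$
For $t\in\mathcal T_j$ and $E_i\in\mathcal I_j$, the right side is within $K_4-1$ of $-N$, if $K_4$ is large.

For $i=2$, the right side is affine in $t$ with slope $(E_2-E_1)/s(E_2)\ge c/k$. So the equation holds at some $t\in\mathcal T_j$ for an interval of values $\alpha_2$ of length at least $c$. Given that time and any $E_3,E_4\in\mathcal I_j$, each of $\alpha_3$ and $\alpha_4$ can range over an interval of length $c\Lambda/k$. The intensity on $\mathcal B_j$ is bounded above and below by positive constants depending on $N$. This proves (15).

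Hence some $\mathcal F_j$ occurs with probability at least $1-\exp(-c_{N,\eta}\Lambda^2)$.

Condition on the first such index $j$ and on the points in $\mathcal B_j$, and choose a time $t$ that witnesses $\mathcal F_j$. For large $N$, the four points have $V(t)\le-N/2$.

Each earlier box is conditioned, independently, on an event of probability at least $1/2$. So the conditional intensity outside $\mathcal B_j$ is at most twice the original one. By (14), with conditional probability at least $1-Ce^{-nN/8}$, all other points have $V(t)>-N/4$.

In that case Proposition 11 shows that each of four unit balls has $P_{t,o}$-mass at least $e^{-2\Lambda-C}$. By Proposition 10, their centres are at least $R$ apart, and $R$ is much larger than $t$. Any three balls of radius $t$ therefore miss one of these unit balls.

By the reverse Fatou lemma, this happens for arbitrarily large $T$ with probability at least
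$$1-Ce^{-nN/8}-\exp(-c_{N,\eta}\Lambda^2).$$
On that event, the lower limit in Theorem 3 is at most $1-e^{-2\Lambda-C}<1$. Let $\Lambda\to\infty$, and then $N\to\infty$. ∎

## References

[AGG] R. Arratia, L. Goldstein, L. Gordon, Two moments suffice for Poisson approximations: the Chen–Stein method, *Ann. Probab.* 17 (1989).

[AP] E. Archer, A. Pein, Parabolic Anderson model on critical Galton–Watson trees in a Pareto environment, arXiv:2202.08636.

[AW] J.-M. Azaïs, M. Wschebor, *Level Sets and Extrema of Random Processes and Fields*, Wiley, 2009.

[BKS] M. Biskup, W. König, R. S. dos Santos, Mass concentration and aging in the parabolic Anderson model with doubly-exponential tails, arXiv:1609.00989.

[DCELU] M. D'Achille, N. Curien, N. Enriquez, R. Lyons, M. Ünel, Ideal Poisson–Voronoi tessellations on hyperbolic spaces, arXiv:2303.16831.

[FM] A. Fiodorov, S. Muirhead, Complete localisation and exponential shape of the parabolic Anderson model with Weibull potential field, arXiv:1311.7634.

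[GKM] J. Gärtner, W. König, S. Molchanov, Almost sure asymptotics for the continuous parabolic Anderson model, *Probab. Theory Related Fields* 118 (2000).

[GWX] X. Geng, S. Wang, W. Xu, Parabolic Anderson model in the hyperbolic space. Part II: Quenched asymptotics, arXiv:2506.20147.

[GX] X. Geng, W. Xu, Parabolic Anderson model in the hyperbolic space. Part I: Annealed asymptotics, arXiv:2506.20146.

[HKS] F. den Hollander, W. König, R. S. dos Santos, The parabolic Anderson model on a Galton–Watson tree, arXiv:2001.05106.

[KLMS] W. König, H. Lacoin, P. Mörters, N. Sidorova, A two cities theorem for the parabolic Anderson model, *Ann. Probab.* 37 (2009).

[Si] B. Simon, Semiclassical analysis of low lying eigenvalues I, *Ann. Inst. H. Poincaré A* 38 (1983).

[ST] N. Sidorova, A. Twarowski, Localisation and ageing in the parabolic Anderson model with Weibull potential, arXiv:1204.1233.
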